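# Analysis of Gibbs samplers for Dirichlet process mixtures via a finite mixture insertion approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the standard Gibbs samplers for Dirichlet process mixtures mix in polynomial time in two basic settings. The first is a Gaussian location kernel in any fixed dimension, with data drawn from a finite mixture. The second is a latent class model of fixed size, with arbitrary data. For the collapsed sampler the bounds hold from every initial partition and need no split–merge moves. They come from an inequality, valid for every bounded kernel, that controls the relaxation time through the marginal likelihood of a finite mixture. The inequality also applies to dynamic mixtures of finite mixtures. It gives quasi-polynomial bounds for arbitrary bounded data under Gaussian and matrix normal kernels whose covariances lie in a compact set. An example shows that, in general, the degree of the polynomial must grow linearly with the number of components.

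## 1 Introduction

Mixture models with an unknown number of components are a standard tool for clustering and density estimation. Their use has long depended on simple Gibbs samplers that reassign one observation at a time (Escobar, 1994; MacEachern, 1994; Escobar and West, 1995; Neal, 2000). Samplers for mixtures are often seen to stall near local modes (Celeux et al., 2000), which has prompted global proposals such as split–merge moves (Jain and Neal, 2004).

Much less is known about how many steps are needed. Petrone et al. (1999) proved uniform ergodicity for Dirichlet process mixtures with bounded kernels. Their minorization bound deteriorates at least exponentially in the sample size $n$, and they remark that improving it seems difficult. Later work treats a fixed number of components. Tosh and Dasgupta (2014) gave lower bounds for the collapsed sampler. Mou et al. (2019) proved polynomial mixing for a specially designed Metropolis algorithm on a tempered two-component posterior. Ascolani and Zanella (2025) studied diffusive behavior and proposed a non-reversible sampler. The Dirichlet process posterior itself is increasingly well understood (Nguyen, 2013; Ascolani, 2026). To our knowledge, however, no subexponential mixing bound is available for its standard samplers, even for well-specified Gaussian data.

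This paper supplies such bounds. Our setting is related to the construction of Yin, Hu and Shen (2020). Building on Miller and Harrison (2018), they place finite mixtures of all sizes under one prior, so that a collapsed sampler can open and close clusters. They use this freedom to estimate the number of clusters, and they do not analyze mixing. The Dirichlet process has the same freedom, and we use it to connect modes. If a prior leaves room for further components, we can insert a whole finite mixture into the current mixing measure and slowly transfer all the mass to it. The log likelihood is concave along this path (Lindsay, 1983), so the path meets no likelihood barrier.

The contributions are threefold. First, Theorem 5.1 bounds the relaxation time for an arbitrary bounded kernel and data set. Second, Theorem 5.2 proves polynomial mixing for the conjugate Gaussian location model. This needs a further argument, because components far in the tails can overfit. Third, Theorem 5.3 shows that the dependence of the general bound on the number of components has the right form. The proofs draw on the path method of Diaconis and Stroock (1991) and Sinclair (1992), and on a device modeled on Lyapunov criteria for Poincaré inequalities (Bakry et al., 2008).

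## 2 Motivating Example

Suppose the data form three distant Gaussian groups. Consider a fit in which one component covers two neighboring groups and two components share the third. With exactly three components, configurations of this kind can be poor local maxima of the likelihood (Jin et al., 2016).

Now let $G$ be the poor mixing measure and $G^*$ a good one. The measure $(1-s)G+sG^*$ has six atoms, and its likelihood is at least that of $G$ for every $s\in[0,1]$. A Dirichlet process gives such measures only a polynomially small penalty. What remains is to show that single reassignments can follow this path, and that this controls convergence from every state.

## 3 Method

### 3.1 Mixture model

Let $f_\theta$, $\theta\in\Theta$, be a family of densities and $H$ a base measure on $\Theta$. We take $H$ nonatomic; otherwise, attach to $\theta$ a uniform label that the kernel ignores. The model is
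$$G\sim\Pi,\qquad \theta_i\mid G\overset{iid}{\sim}G,\qquad x_i\mid\theta_i\sim f_{\theta_i},\qquad i=1,\dots,n.$$
We assume $n\ge2$ and that each $f_\theta(x_i)$ is bounded in $\theta$. Write
$$f_G=\int f_\theta\,G(d\theta),\qquad L(G)=\prod_i f_G(x_i),\qquad \hat L=\sup_G L(G),\qquad m=\int L\,d\Pi>0.$$
The posterior of $G$ is $\Pi_n(dG)=L(G)\Pi(dG)/m$. The posterior of $\boldsymbol\theta=(\theta_1,\dots,\theta_n)$ is denoted by $\pi$. Ties among the $\theta_i$ define a partition $\mathcal C$ of the observations.

### 3.2 Priors that admit new components

We consider two priors. One is the Dirichlet process $\mathrm{DP}(\alpha,H)$. The other is the dynamic mixture of finite mixtures (MFM) of McCullagh and Yang (2008) and Frühwirth-Schnatter et al. (2021). It draws $K\sim p$, weights from $\mathrm{Dir}_K(\alpha/K,\dots,\alpha/K)$, and $K$ atoms from $H$. We assume $p(K)>0$ for all $K\ge1$ and $\sup_Kp(K)/p(K+1)<\infty$, as holds for a geometric prior.

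**Proposition 1.** *Put $\gamma=\alpha+1$. For either prior there is $c_0>0$, depending only on $\alpha$ and $p$, such that for all measurable $h\ge0$,*
$$c_0\int_0^1\{w(1-w)\}^{\gamma-1}\iint h\{(1-w)G+w\delta_\theta\}\,\Pi(dG)H(d\theta)\,dw\le\int h\,d\Pi. \tag{1}$$

### 3.3 An auxiliary finite mixture

Let $\Pi^{(k)}$ be the law of $\sum_{j\le k}p_j\delta_{\theta_j}$, with $\mathrm{Dir}_k(\gamma,\dots,\gamma)$ weights and independent atoms from $H$. This has the form of the $k$-component layer of the static MFM used by Yin, Hu and Shen. Its marginal likelihood is $m_k=\int L\,d\Pi^{(k)}$. It appears only in the analysis, and the samplers do not know $k$.

## 4 Bayesian Inference

### 4.1 MCMC algorithms

The *Pólya urn sampler* resamples $\theta_i$ given $\boldsymbol\theta_{-i}$ and the data. The *collapsed sampler* resamples $\mathcal C$ given the data and its restriction $\mathcal C_{-i}$ to the other observations. For the Dirichlet process these are Algorithms 1 and 3 of Neal (2000). Explicitly, put $q(c)=\int\prod_{j\in c}f_\theta(x_j)H(d\theta)$. The collapsed sampler moves $i$ to an existing cluster $c$ with weight $|c|\,q(c\cup\{i\})/q(c)$, and to a new cluster with weight $\alpha q(\{i\})$. A *random scan* picks $i$ uniformly at each step.

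### 4.2 Measuring convergence

Let $T$ be the smallest constant such that, for all $u\in L^2(\pi)$,
$$\operatorname{Var}_\pi(u)\le T\sum_{i=1}^nE_\pi\operatorname{Var}(u\mid\boldsymbol\theta_{-i}).$$
Let $\pi_{\min}$ be the smallest positive posterior probability of a partition.

**Proposition 2.** *Both random scan samplers have spectral gap at least $1/(nT)$. From any partition of positive posterior probability, the collapsed sampler is within total variation distance $\epsilon$ of its target after*

- *$\lceil nT\log\{1/(\epsilon\pi_{\min})\}\rceil$ random scan steps, or*
- *$\lceil n^2T\log\{1/(\epsilon^2\pi_{\min})\}\rceil$ sweeps in any fixed order.*

We write $t_{\rm mix}$ for the worst-case random scan mixing time of the collapsed sampler at $\epsilon=1/4$. Mixing in other reversible moves with a fixed probability preserves the gap bound up to a constant. This covers split–merge moves and the parameter refreshment of Neal's Algorithm 2.

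## 5 Theory

Our first result places no assumption on how the data arose. All proofs are in the Supplementary Materials.

**Theorem 5.1.** *For either prior and every $k\ge1$,*
$$T\le(Ckn)^{(k+1)\gamma+3}\,\frac{\hat L}{m_k},$$
*where $C$ depends only on $\alpha$ and $p$.*

Thus the samplers relax in polynomial time whenever a finite mixture of bounded size has marginal likelihood within a polynomial factor of the nonparametric maximum. The number and depth of the local maxima of finite mixture likelihoods play no role.

Next let $f_\theta=\varphi(\cdot-\theta)$, where $\varphi$ is the standard normal density on $\mathbb R^d$. Any known covariance reduces to this case by a linear map.

**Theorem 5.2.** *Let $x_1,\dots,x_n$ be a random sample from $f_0=f_{G_0}$, where $G_0=\sum_{j\le k}p_j^0\delta_{\xi_j}$ has distinct atoms and positive weights. Suppose $H$ has a density that is bounded away from zero near each $\xi_j$, and that $\int|\theta|^{4d}dH<\infty$. Under the Dirichlet process prior, with probability tending to one,*
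$$T\le n^b,\qquad t_{\rm mix}\le n^{b+3},\qquad b=(2k+1)(\alpha+1)+(2k+3)d+12.$$
*If $H$ has bounded support, the same holds for the dynamic MFM.*

The conditions hold for every nondegenerate Gaussian base measure. The exponent does not depend on the weights or on the separation of the true components. These affect only how large $n$ must be.

For the converse, take observations in the cells of a $k\times k$ table. Let the kernel family consist of the $2k$ uniform distributions on a single row or a single column, and let $H$ give each probability $1/(2k)$. Suppose every cell is observed $n/k^2$ times. A mixture of $k$ components then fits the data exactly.

**Theorem 5.3.** *Fix $\alpha>0$ and $k\ge\max(16,\alpha+2)$. In this example, under the Dirichlet process prior, the inverse spectral gap of the random scan collapsed sampler lies between $cn^{(k-1-\alpha)/2}$ and $Cn^{(2k+1)(\alpha+1)+4}$ for all large multiples $n$ of $k^2$. The positive constants $c,C$ depend on $k$ and $\alpha$.*

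## 6 Application to Categorical and Matrix-Valued Data

Both results below hold for either prior and for deterministic data.

In a latent class model (see Dunson and Xing, 2009), each observation has $r$ categorical coordinates with at most $a$ levels. The coordinates are independent given $\theta$, and $H$ is a product of Dirichlet distributions.

**Corollary 6.1.** *For a latent class model there is $C$, depending only on $r$, $a$ and the prior, such that $t_{\rm mix}\le n^C$ for every data set.*

Now let $\theta=(\mu,\Sigma)\in\mathbb R^d\times\mathcal S$ index Gaussian densities, where $\mathcal S$ is a compact set of positive definite matrices. Under $H$, let $\mu$ be nondegenerate Gaussian and independent of $\Sigma$. Assume that every ball of radius $\epsilon\le1$ centered in $\mathcal S$ has probability at least $c\epsilon^D$, for some fixed $c>0$ and $D$. Taking $\mathcal S$ to consist of Kronecker products $V\otimes U$ gives matrix normal components with their own row and column covariances.

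**Corollary 6.2.** *In this model, every data set with $\max_i|x_i|\le\rho$, where $\rho\ge1$, satisfies*
$$t_{\rm mix}\le\exp\{C(\rho^2+\log n)^{d+1}\},$$
*where $C$ depends only on $d$, $\mathcal S$ and the prior.*

In particular, mixing is quasi-polynomial with high probability under any sub-Gaussian data distribution, whether or not the model is correct.

## 7 Discussion

Leaving the number of components open has a computational benefit as well as a statistical one. It lets a sampler that moves one observation at a time use the concavity of the likelihood in the mixing measure.

The results have limits. The exponents are large and grow with the dimension, so they do not give practical run lengths or show that split–merge moves are useless. We have not proved an analogous bound for the static MFM. There, shrinking $K$ existing weights has a prior cost exponential in $K$, and the proof of (1) fails. Unrestricted inverse-Wishart covariances are also not covered, since $\hat L=\infty$. Finally, the example in Theorem 5.3 is not identifiable, so the exponent in Theorem 5.2 may still be improvable to one free of $k$.

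## Supplementary Materials

### S1 Proof of Proposition 1

We use a standard property of the Dirichlet process (Sethuraman, 1994; Pitman, 1996). Let $G\sim\mathrm{DP}(\alpha,H)$ and $\theta\mid G\sim G$. Put $w=G(\{\theta\})$ and $G^-=(G-w\delta_\theta)/(1-w)$. Then
$$w\sim\mathrm{Beta}(1,\alpha),\quad\theta\sim H,\quad G^-\sim\mathrm{DP}(\alpha,H)\quad\text{are independent.} \tag{2}$$
Since $\alpha(1-w)^{\alpha-1}\ge\alpha\{w(1-w)\}^\alpha$, this gives (1).

For the dynamic MFM, put $a=\alpha/(K+1)$ and $a'=\alpha/K$. By a size-biased choice of one atom, the prior given $K+1$ components is the law of $(1-w)G+w\delta_\theta$. Here $w\sim\mathrm{Beta}(1+a,Ka)$, $\theta\sim H$, and $G$ has $K$ atoms with $\mathrm{Dir}_K(a)$ weights, all independently. Since $a\le\alpha/2\le Ka<\alpha$, the beta density is at least $c\{w(1-w)\}^\alpha$, uniformly in $K$.

The density of $\mathrm{Dir}_K(a')$ relative to $\mathrm{Dir}_K(a)$ is at most
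$$\frac{\Gamma(\alpha)}{\Gamma(Ka)}\Big(1+\frac1K\Big)^K\Big\{\frac{\Gamma(1+a)}{\Gamma(1+a')}\Big\}^K.$$
This is bounded in $K$, because $a'-a\le\alpha/K^2$. Summing over $K$ and using $p(K)\le Cp(K+1)$ proves (1). ∎

### S2 Proof of Proposition 2

The Dirichlet form of the random scan Pólya urn sampler is $n^{-1}\sum_iE\operatorname{Var}(u\mid\boldsymbol\theta_{-i})$. Since $\mathcal C_{-i}$ is a function of $\boldsymbol\theta_{-i}$, we have $E\operatorname{Var}(u\mid\boldsymbol\theta_{-i})\le E\operatorname{Var}(u\mid\mathcal C_{-i})$. This proves both gap bounds. The collapsed updates $P_i$ are orthogonal projections, so their average has nonnegative spectrum. The usual $L^2$ estimate then gives the random scan bound.

For sweeps we use a standard argument for products of projections. Let $u_0$ have mean zero, and put $u_i=P_iu_{i-1}$. Then
$$\|u_0-P_iu_0\|^2\le\|u_0-u_i\|^2\le n\sum_j\|u_{j-1}-u_j\|^2=n(\|u_0\|^2-\|u_n\|^2).$$
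Summing over $i$ gives $\|u_n\|^2\le\{1-1/(n^2T)\}\|u_0\|^2$. The same holds in any order, and the $L^2$ estimate applies again. ∎

### S3 Proof of Theorem 5.1

Given $G$ and the data, the $\theta_i$ are independent with laws $f_\theta(x_i)G(d\theta)/f_G(x_i)$. Call their joint law $\mu_G$. By truncation it suffices to consider bounded $u$. Put
$$F(G)=E_{\mu_G}u,\qquad v(G)=\operatorname{Var}_{\mu_G}(u),\qquad \bar v=\int v\,d\Pi_n,$$
and set $v(G)=0$ if $L(G)=0$. The law of total variance and the Efron–Stein inequality give
$$\operatorname{Var}_\pi(u)=\bar v+\operatorname{Var}_{\Pi_n}(F),\qquad \bar v\le\sum_iE\operatorname{Var}(u\mid\boldsymbol\theta_{-i},G)\le\sum_iE\operatorname{Var}(u\mid\boldsymbol\theta_{-i}). \tag{3}$$
It therefore suffices to bound $\operatorname{Var}_{\Pi_n}(F)$ by a multiple of $\bar v$. Let $I=[1/(4n),1-1/(4n)]$.

**Lemma S1.** *Suppose $L(G),L(G')>0$, and put $G_s=(1-s)G+sG'$. Then*
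$$\min\{L(G),L(G')\}\,\{F(G)-F(G')\}^2\le72n^3\int_IL(G_s)v(G_s)\,ds.$$

*Proof.* Generate $\mu_{G_s}$ as follows. Mark observation $i$ independently with probability $sf_{G'}(x_i)/f_{G_s}(x_i)$. Draw $\theta_i$ from its law under $\mu_{G'}$ if it is marked, and under $\mu_G$ otherwise. Let $N$ be the number of marks.

The event $\{N=0\}$ has probability $(1-s)^nL(G)/L(G_s)$, and the conditional law given this event is $\mu_G$. For $s\in I_0=[1/(4n),1/(2n)]$ we have $(1-s)^n\ge1/2$, so Cauchy–Schwarz gives
$$L(G)\{F(G)-F(G_s)\}^2\le2L(G_s)v(G_s).$$
The symmetric bound holds for $G'$ when $s\in I_1=1-I_0$.

The marked law depends on $s$ through the factor $s^N(1-s)^{n-N}$ and a normalizing constant. Hence
$$\frac{d}{ds}F(G_s)=\frac{\operatorname{Cov}(u,N)}{s(1-s)}.$$
Since $\operatorname{Var}N\le n/4$, the square of this derivative is at most $16n^3v(G_s)$ on $I$. Also $L(G_s)\ge\min\{L(G),L(G')\}$, by concavity of $\log L$.

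Split $F(G)-F(G')$ into three differences at points $s_0\in I_0$ and $s_1\in I_1$. Square, and average over both points. The resulting constant is at most $3(8n+16n^3)\le72n^3$. ∎

**Lemma S2.** *For all measurable $h\ge0$,*
$$\int_I\iint h\{(1-s)G+sG^*\}\,\Pi(dG)\Pi^{(k)}(dG^*)\,ds\le J\int h\,d\Pi,$$
*where $J=c_0^{-k}\,\Gamma(k\gamma)\Gamma(\gamma)^{-k}(4n)^{(k+1)\gamma}$.*

*Proof.* Apply (1) $k$ times, with variables $V_1,\dots,V_k$. The argument of $h$ becomes $(1-s)G+\sum_jW_j\delta_{\theta_j}$, where
$$W_j=V_j\prod_{i<j}(1-V_i),\qquad 1-s=\prod_j(1-V_j).$$
We have $V_j\ge W_j$, and the Jacobian of $V\mapsto W$ is at most one. Writing $W_j=sp_j$, the measure $\prod_j\{V_j(1-V_j)\}^{\gamma-1}dV$ therefore dominates
$$(1-s)^{\gamma-1}\prod_jW_j^{\gamma-1}\,dW=s^{k\gamma-1}(1-s)^{\gamma-1}\,ds\,\prod_jp_j^{\gamma-1}\,dp.$$
Normalize the Dirichlet density, and use $s,1-s\ge1/(4n)$ on $I$. ∎

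**Lemma S3.** *Let $t>0$, and suppose $m_k(t)=\int_{\{L\le t\}}L\,d\Pi^{(k)}>0$. There is a number $\kappa$ such that*
$$\int_{\{L\le t\}}(F-\kappa)^2\,d\Pi_n\le72n^3J\,\frac{t}{m_k(t)}\,\bar v.$$

*Proof.* Draw $G^*$ from the law $\mathbf 1\{L\le t\}L\,d\Pi^{(k)}/m_k(t)$, and put $\kappa=EF(G^*)$. By Jensen's inequality, the left side is at most
$$\frac1{m\,m_k(t)}\iint_{L(G),L(G^*)\le t}L(G)L(G^*)\{F(G)-F(G^*)\}^2\,\Pi(dG)\Pi^{(k)}(dG^*).$$
On this region $L(G)L(G^*)\le t\min\{L(G),L(G^*)\}$. Apply Lemma S1, and then Lemma S2 with $h=Lv$. Finally, $\int Lv\,d\Pi=m\bar v$. ∎

Taking $t=\hat L$ and using (3) gives $T\le1+72n^3J\hat L/m_k$. The theorem follows from $\hat L\ge m_k$ and $\Gamma(k\gamma)\le(k\gamma)^{k\gamma}$. ∎

### S4 Proofs of the corollaries

**Lemma S4.** *Let $G^\circ=\sum_{j\le k}p_j^\circ\delta_{\theta_j^\circ}$. Suppose $f_\theta(x_i)\ge(1-1/n)f_{\theta_j^\circ}(x_i)$ for all $i$ and all $\theta\in U_j$. Then the event*
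$$\{p_j\ge(1-1/n)p_j^\circ\ \text{ and }\ \theta_j\in U_j\ \text{ for all }j\}$$
*has $\Pi^{(k)}$-probability at least $n^{-k\gamma}\prod_jH(U_j)$. On this event $L\ge L(G^\circ)/16$.*

*Proof.* Substitute $p=(1-1/n)p^\circ+p'/n$, with $p'$ in the simplex. The Jacobian is $n^{-(k-1)}$, and $p_j^{\gamma-1}\ge(p_j'/n)^{\gamma-1}$. The likelihood bound follows from $(1-1/n)^{2n}\ge1/16$. ∎

We also need bounds on $\pi_{\min}$. Under either prior, every partition has prior probability at least $e^{-Cn\log n}$. For the dynamic MFM, condition on $K=n$ and use $p(n)\ge c^n$.

In the Gaussian models with $|x_i|\le\rho$, integrating over a fixed bounded set of positive $H$-mass gives $q(c)\ge e^{-C|c|\rho^2}$. Since $m\le C^n$,
$$\log(1/\pi_{\min})\le Cn(\rho^2+\log n). \tag{4}$$
The same argument gives $\log(1/\pi_{\min})\le Cn\log n$ for latent class models.

*Proof of Corollary 6.1.* There are at most $a^r$ possible observations. By Carathéodory's theorem, $\hat L$ is attained by some $G^\circ$ with $k\le a^r$ atoms. Take
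$$U_j=\{\theta:\theta\ge(1-1/(rn))\theta_j^\circ\ \text{coordinatewise}\}.$$
Every Dirichlet density dominates a multiple of one whose parameters are all at least one. The substitution in Lemma S4 therefore gives $H(U_j)\ge n^{-C}$. Hence $\hat L/m_k\le n^C$. Apply Theorem 5.1 and Proposition 2. ∎

The next lemma is the moment matching argument of Ghosal and van der Vaart (2001).

**Lemma S5.** *Let $\rho\ge1$, and let $G$ be supported on $\{|\mu|\le\rho\}\times\mathcal S$. There is $G^\circ$ on the same set, with at most $C(\rho^2+\log n)^d$ atoms, such that $|f_{G^\circ}(x)/f_G(x)-1|\le n^{-4}$ for $|x|\le\rho$.*

*Proof.* Write $f_\theta(x)=c_\Sigma e^{-Q_\theta(x)}$, where $Q_\theta$ is quadratic in $x$ and $0\le Q_\theta(x)\le C_1\rho^2$. Replace the exponential by its Taylor polynomial of degree $l=\lceil C(\rho^2+\log n)\rceil$. For large enough $C$, the relative error is at most
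$$e^{C_1\rho^2}\frac{(C_1\rho^2)^{l+1}}{(l+1)!}\le\frac{n^{-4}}4.$$
The approximations are polynomials in $x$, lying in a space of dimension at most $(2l+1)^d$. Carathéodory's theorem gives $G^\circ$ with at most $(2l+1)^d+1$ atoms and the same average polynomial as $G$. ∎

*Proof of Corollary 6.2.* Projecting $\mu$ onto $\{|\mu|\le\rho\}$ in the $\Sigma^{-1}$ metric does not decrease any $f_\theta(x_i)$. Lemma S5 thus gives $G^\circ$ with $k\le C(\rho^2+\log n)^d$ atoms and $L(G^\circ)\ge c\hat L$.

In Lemma S4, take for $U_j$ the balls of radius $c/(n\rho^2)$ around these atoms. They satisfy $H(U_j)\ge e^{-C(\rho^2+\log n)}$. Hence $\log(\hat L/m_k)\le Ck(\rho^2+\log n)$. Apply Theorem 5.1, Proposition 2 and (4). ∎

### S5 Proof of Theorem 5.2

In this section constants may depend on $G_0,H,d$ and the prior, and $n$ is large. The abbreviation "whp" means with probability tending to one. Put
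$$\ell=\log n,\qquad R=\ell^{1/(4d)},\qquad\eta=\ell^{d+1}/\sqrt n.$$
Gaussian tail bounds show that whp
$$|x_i|\le2\sqrt\ell,\qquad f_0(x_i)\ge n^{-2}\qquad\text{for all }i. \tag{5}$$

Let $B_j$ be disjoint balls centered at $\xi_j$, with a common radius of at most one. Put $\Delta(\theta)=\min\{1,\min_j|\theta-\xi_j|^2\}$ and
$$M(G)=\sum_j|G(B_j)-p_j^0|+\sum_j\Big|\int_{B_j}(\theta-\xi_j)\,dG\Big|+\int\Delta\,dG.$$

The next three lemmas are variants of known likelihood tools, proved here in the form we need. For the first, compare Nguyen (2013) and Wu and Yang (2020). For the second, see Zhang (2009) and Saha and Guntuboyina (2020). The third is related to recent parametric rates for nonparametric maximum likelihood on a fixed compact set, discussed in arXiv:2612.29396.

**Lemma S6.** *For every probability measure $G$ on $\mathbb R^d$, $M(G)\le C\|f_G-f_0\|_1$.*

*Proof.* Let $\mathcal A$ be the algebra of Fourier transforms of compactly supported finite complex measures. We have
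$$\int e^{i\omega\cdot\theta}\,d(G-G_0)=e^{|\omega|^2/2}\int e^{i\omega\cdot x}(f_G-f_0)\,dx.$$
So every $g\in\mathcal A$ satisfies $|\int g\,d(G-G_0)|\le C_g\|f_G-f_0\|_1$.

The function $\psi(\theta)=\int_{|\omega|\le1}(1-\cos\omega\cdot\theta)\,d\omega$ belongs to $\mathcal A$ and is comparable to $\min(1,|\theta|^2)$. Taking $g=\prod_j\psi(\cdot-\xi_j)$ bounds $\int\Delta\,dG$.

Multiply $\prod_{i\ne j}\psi(\cdot-\xi_i)$ by constants and by sines of the coordinates of $\theta-\xi_j$. Sums of these products realize arbitrary values and gradients at $\xi_1,\dots,\xi_k$. Hence $\mathbf 1_{B_j}$, and each coordinate of $(\theta-\xi_j)\mathbf 1_{B_j}$, differs from a member of $\mathcal A$ by at most $C\Delta$. This bounds the other terms. ∎

Write $d_H^2(f,g)=\int(\sqrt f-\sqrt g)^2$.

**Lemma S7.** *Whp, every $G$ with $L(G)\ge L(G_0)$ satisfies $d_H(f_G,f_0)\le\eta$.*

*Proof.* Move all mass outside $\{|\theta|\le5\sqrt\ell\}$ radially onto its boundary. Apply Lemma S5, and round the atoms and weights to mesh $n^{-5}$. This produces $G'$, in a fixed set of at most $\exp(C\ell^{d+1})$ measures, with $|f_G-f_{G'}|\le n^{-3}$ on $E=\{|x|\le2\sqrt\ell\}$.

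Put $g=(nf_{G'}+f_0)/(n+1)$. By (5), $f_G(x_i)\le(1+1/n)g(x_i)$. So $L(G)\ge L(G_0)$ implies $\prod_i(g/f_0)(x_i)\ge e^{-1}$. For fixed $g$, Markov's inequality applied to the square root bounds the probability of this event by $\exp\{1/2-nd_H^2(g,f_0)/2\}$. A union bound gives $d_H^2(g,f_0)\le C\ell^{d+1}/n$ whp, for all such $g$.

Next, $\int_E|f_G-g|\le3/n$ and
$$\int_{E^c}g\le2\int_{E^c}f_0+2d_H^2(g,f_0)\le C\ell^{d+1}/n.$$
Therefore $d_H^2(f_G,g)\le\|f_G-g\|_1\le C\ell^{d+1}/n$. The triangle inequality finishes the proof. ∎

**Lemma S8.** *Whp, every $G$ supported on $\{|\theta|\le R\}$ satisfies $\log\{L(G)/L(G_0)\}\le2\ell^{2/3}$.*

*Proof.* Put $s_G=f_G/f_0-1$ and $\sigma=\|s_G\|_2$, with norms now taken under $f_0$. Lemma S6 and Cauchy–Schwarz give $M(G)\le C\sigma$.

Let $V_j$ be the Voronoi cell of $\xi_j$. For multi-indices $\beta$, define
$$a_{j\beta}=\int_{V_j}(\theta-\xi_j)^\beta\,d(G-G_0),\qquad e_{j\beta}(x)=\frac{\varphi(x-\xi_j)\,\mathrm{He}_\beta(x-\xi_j)}{\beta!\,f_0(x)},$$
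where $\mathrm{He}_\beta$ is the Hermite polynomial. The Hermite generating function gives $s_G=\sum a_{j\beta}e_{j\beta}$. Since $s_G$ has mean zero, we may center each $e_{j\beta}$, and we do so.

The definition of $M$ gives $|a_{j\beta}|\le C\sigma(2R)^{|\beta|}$. The inequality $f_0\ge p_j^0\varphi(\cdot-\xi_j)$, orthogonality, and the hypercontractive bound $\|\mathrm{He}_\beta\|_{L^4(\varphi)}\le3^{|\beta|/2}\sqrt{\beta!}$ give
$$\|e_{j\beta}\|_2\le\frac C{\sqrt{\beta!}},\qquad\|e_{j\beta}\|_4\le\frac{C\,2^{|\beta|}}{\sqrt{\beta!}}.$$
Also $A:=\sum_{j,\beta}(4R)^{|\beta|}/\sqrt{\beta!}\le e^{CR^2}=n^{o(1)}$.

We claim that whp, simultaneously for all such $G$,
$$\Big|\sum_is_G(x_i)\Big|\le\sqrt n\,\sigma\ell^{1/3},\qquad\sum_is_G(x_i)^2\ge\frac{n\sigma^2}2,\qquad\max_i|s_G(x_i)|\le n^{1/3}\sigma. \tag{6}$$

For the first bound, split the series at degree $l=\lceil C'R^2\rceil$, with $C'$ so large that $2^{-l}A\to0$. The tail has norm $o(\sigma)$. Bounded term by term, its sum over the sample is at most $\sqrt n\,\sigma$ times a variable that is free of $G$ and has mean $O(2^{-l}A)$. The leading part has norm at most $2\sigma$ and lies in a fixed space of centered functions, of dimension $N\le k(l+1)^d=O(\ell^{1/2})$. Over the unit ball of this space, the supremum of $n^{-1/2}|\sum_ig(x_i)|$ has second moment $N$. Markov's inequality gives the first bound.

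For the second, expand the square. Then $|n^{-1}\sum_is_G(x_i)^2-\sigma^2|$ is at most $\sigma^2$ times a variable that is free of $G$ and has mean $O(A^2/\sqrt n)$. For the third, sum the bounds $E\max_i|e_{j\beta}(x_i)|\le n^{1/4}\|e_{j\beta}\|_4$. This proves (6).

Put $y=\sqrt n\,\sigma$. If $y\le\ell$, then $|s_G(x_i)|\le1/2$. Using $\log(1+s)\le s-s^2/4$ on this range,
$$\log\{L(G)/L(G_0)\}\le y\ell^{1/3}-y^2/8\le2\ell^{2/3}.$$
The middle expression is negative at $y=\ell$. By concavity along the segment from $G_0$ to $G$, the log likelihood ratio is also negative whenever $y>\ell$. ∎

We now prove the theorem on the event where (5) and Lemmas S7 and S8 hold. Put
$$t=nL(G_0),\qquad\mathcal B=\{G:L(G)>t\},\qquad W(G)=G(|\theta|>R).$$

**Step 1: measures outside $\mathcal B$.** Apply Lemma S4 with $G^\circ=G_0$ and with $U_j$ the ball of radius $n^{-2}$ around $\xi_j$. On the resulting event each ratio $f_G(x_i)/f_0(x_i)$ is at most $1+C/n$, so $L\le t$. Hence $m_k(t)\ge cL(G_0)n^{-k\gamma-2kd}$. Lemma S3 gives a number $\kappa$ with
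$$\int_{\mathcal B^c}(F-\kappa)^2\,d\Pi_n\le Cn^{(2k+1)\gamma+2kd+4}\,\bar v. \tag{7}$$
If $H$ has bounded support, Lemma S8 gives $\Pi(\mathcal B)=0$. Then (3) and (7) prove the bound on $T$ for either prior. From now on $\Pi$ is the Dirichlet process.

**Step 2: every $G\in\mathcal B$ has a small but nonnegligible mass far away.** Suppose $W(G)\le n^{-3}$. Replace the part of $G$ outside the ball of radius $R$ by $W(G)G_0$, and call the result $\tilde G$. By (5), $f_G(x_i)\le f_{\tilde G}(x_i)+f_0(x_i)/n$. Lemma S8, applied to $(n\tilde G+G_0)/(n+1)$, gives $L(G)\le e^{1+2\ell^{2/3}}L(G_0)<t$. Thus $W(G)>n^{-3}$ on $\mathcal B$.

For $G\in\mathcal B$, Lemmas S6 and S7 give $M(G)\le C\eta$. Using $e^z\ge1+z$, for every $x$,
$$\begin{aligned}\int_{\cup_jB_j}\varphi(x-\theta)\,dG&\ge\sum_j\varphi(x-\xi_j)\int_{B_j}\Big\{1+(x-\xi_j)\cdot(\theta-\xi_j)-\tfrac12|\theta-\xi_j|^2\Big\}\,dG\\&\ge\{1-C\eta(1+|x|)\}f_0(x).\end{aligned} \tag{8}$$

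Let $S=\{|x|>R/2\}$. A component with $|\theta|>R$ puts at least half its mass in $S$. Together with (8), this gives
$$\int_S(f_G-f_0)\ge W(G)/2-C\eta e^{-cR^2}.$$
By Lemma S7, the left side is at most $2\eta(\int_Sf_0)^{1/2}+\eta^2$. Hence $W(G)\le C\eta e^{-cR^2}+2\eta^2$.

Put $\varepsilon=\ell\eta$ and $\bar w=1/(2n\varepsilon)$. Since $e^{-cR^2}$ decays faster than any power of $\ell$,
$$n^{-3}<W(G)\le\bar w\qquad\text{for all }G\in\mathcal B. \tag{9}$$

**Step 3: deleting a far atom.** Define a measure on pairs by
$$Q(dG,d\theta)=\mathbf 1_{\mathcal B}(G)\,\Pi_n(dG)\,\frac{\mathbf 1\{|\theta|>R\}\,G(d\theta)}{W(G)}.$$
Its first marginal is $\Pi_n$ restricted to $\mathcal B$. Define $w$ and $G^-$ as in (2).

Deleting $\theta$ does not reduce the mass in the balls $B_j$. So (5) and (8) give $f_{G^-}(x_i)\ge(1-\varepsilon)f_0(x_i)$. Therefore, $Q$-almost everywhere,
$$\frac{L(G)}{L(G^-)}\le\Lambda(w,\theta):=\prod_i\Big\{1-w+(1+2\varepsilon)w\frac{\varphi(x_i-\theta)}{f_0(x_i)}\Big\}. \tag{10}$$
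The function $\Lambda$ does not depend on $G^-$. For fixed $\theta$ and $w\le\bar w$, its expectation over the data is $(1+2\varepsilon w)^n\le e$.

By (2) and (9), in the coordinates $(w,\theta,G^-)$ we have
$$Q\le\frac{L(G)}m\,\frac{\mathbf 1\{w\le\bar w,\ |\theta|>R\}}{\max(w,n^{-3})}\,\alpha(1-w)^{\alpha-1}\,dw\,H(d\theta)\,\Pi(dG^-). \tag{11}$$
By (10) and (11), the marginal of $G^-$ under $Q$ is at most $D\,\Pi_n$, where
$$D=\int_{|\theta|>R}\int_0^{\bar w}\frac{\Lambda(w,\theta)\,\alpha(1-w)^{\alpha-1}}{\max(w,n^{-3})}\,dw\,H(d\theta).$$
We have $ED\le C\ell\,H(|\theta|>R)$. This tends to zero, because $R^{4d}=\ell$ and $H$ has a finite moment of order $4d$. So $D\le1/4$ whp.

**Step 4: the cost of deletion.** We first show that whp $\Lambda\le n^{3d+4}$ for all $w\le\bar w$ and all $\theta$. If $|\theta|>5\sqrt\ell$, then by (5) every factor in (10) is at most one. Otherwise (5) gives
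$$|\partial_w\log\Lambda|\le Cn^3,\qquad|\nabla_\theta\log\Lambda|\le7n\sqrt\ell.$$
Take a grid of mesh $n^{-3}$ in $w$ and $n^{-2}$ in $\theta$. It has at most $n^{3d+3}$ points, and $\Lambda$ varies by a bounded factor within each cell. Markov's inequality and a union bound prove the claim.

Consequently $L(G)\le n^{3d+4}\min\{L(G),L(G^-)\}$. Apply Lemma S1 to the segment from $G^-$ to $G$, whose points are $(1-sw)G^-+sw\delta_\theta$. Integrate using (11), with $\max(w,n^{-3})\ge n^{-3}$.

For fixed $s\in I$, substitute $w'=sw$. Then $dw\le4n\,dw'$, and $(1-w)^{\alpha-1}\le2(1-w')^{\alpha-1}$ because $w\le1/2$. By (2), the remaining integral is at most $\int Lv\,d\Pi=m\bar v$. Thus
$$\int\{F(G)-F(G^-)\}^2\,dQ\le576\,n^{3d+11}\,\bar v. \tag{12}$$

**Step 5: conclusion.** Let $\|\cdot\|$ be the norm of $L^2(\Pi_n)$. By Minkowski's inequality, (12) and $D\le1/4$,
$$\|(F-\kappa)\mathbf 1_{\mathcal B}\|\le(576\,n^{3d+11}\bar v)^{1/2}+\tfrac12\|F-\kappa\|.$$
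Add the square root of (7). Since $F$ is bounded, the last term can be absorbed on the left. This gives
$$\operatorname{Var}_{\Pi_n}(F)\le C\{n^{(2k+1)\gamma+2kd+4}+n^{3d+11}\}\,\bar v.$$
By (3), $T\le n^b$ for large $n$. Proposition 2, (4) and (5) then give $t_{\rm mix}\le n^{b+3}$. ∎

### S6 Proof of Theorem 5.3

The uniform mixture of the $k$ rows attains $\hat L$. Lemma S4, Theorem 5.1 and Proposition 2 give the upper bound.

For the lower bound, put $N=n/k^2$. Let $y_1,\dots,y_k$ and $z_1,\dots,z_k$ be the total masses that $G$ gives to the rows and to the columns, and put $\tau=\sum_iy_i$. Under the prior, $(y,z)$ is Dirichlet with all parameters equal to $\alpha/(2k)$. The numbers $k(y_i+z_j)$ lie in $[0,k]$ and average to one. Hence
$$\frac{L(G)}{\hat L}=\prod_{i,j}\{k(y_i+z_j)\}^N\le\exp\Big[-cn\Big\{\sum_i\Big(y_i-\frac\tau k\Big)^2+\sum_j\Big(z_j-\frac{1-\tau}k\Big)^2\Big\}\Big].$$
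For $\tau\in[1/4,3/4]$, the prior density is bounded near the segment where the exponent vanishes. Integrating over the $2k-2$ transverse directions gives
$$\int_{\{1/4\le\tau\le3/4\}}L\,d\Pi\le C\hat Ln^{-(k-1)}.$$

Now consider the event that $\tau\le1/n$ and $z/(1-\tau)$ is within $n^{-1/2}$ of the uniform vector. It has prior probability at least $cn^{-(\alpha+k-1)/2}$, and $L\ge c\hat L$ on it. Therefore
$$\Pi_n(1/4\le\tau\le3/4)\le Cn^{-(k-1-\alpha)/2}. \tag{13}$$

Call a cluster *pure* if it lies in one cell. Every other cluster lies in a unique row or a unique column. Let $Z(\mathcal C)$ be the number of observations in impure row clusters minus the number in impure column clusters. A pure cluster has at most $N$ members, so one update changes $Z$ by at most $2N+2$.

Let $S$ be the number of observations whose parameter is a row. Given $\mathcal C$, each pure cluster is independently of row or column type with equal probability. So $S-n/2$ has conditional mean $Z/2$ and conditional variance at most $Nn/4$. If $|Z|\le2N+2$, then Chebyshev's inequality and $k\ge16$ give $|S-n/2|\le n/8$ with conditional probability at least $1/2$.

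Given $\boldsymbol\theta$, we have $\tau\sim\mathrm{Beta}(\alpha/2+S,\alpha/2+n-S)$. When $|S-n/2|\le n/8$ and $n$ is large, this lies in $[1/4,3/4]$ with probability at least $1/2$. By (13),
$$\pi(|Z|\le2N+2)\le Cn^{-(k-1-\alpha)/2}.$$

Take the test function $u=\mathbf 1\{Z>0\}$. Its Dirichlet form is at most this probability. By the symmetry between rows and columns, its variance tends to $1/4$. The lower bound follows. ∎
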